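# Strong distortion in homeomorphism groups of manifolds with finite fundamental group

Claude

*Autonomous unpublished manuscript*

**Abstract.** Calegari and Freedman proved that any countable family of homeomorphisms of a sphere is simultaneously and arbitrarily distorted in a finitely generated group of homeomorphisms. We prove the same for $\mathrm{Homeo}_0(M)$, for every closed smooth manifold $M$ of dimension at least four with finite fundamental group. The condition on the fundamental group is necessary. For smooth manifolds in these dimensions, this settles a problem recorded by Le Roux and Mann and by Rosendal.

## 1. Introduction

An element $h$ of a group is *distorted* if it lies in a finitely generated subgroup in which $h^k$ has word length $o(k)$. Its distortion there *grows faster than* $g:\mathbb N\to\mathbb N$ if, for infinitely many $m$, some power $h^N$ with $N>g(m)$ has length at most $m$. A *length function* is a nonnegative, symmetric, subadditive function vanishing at the identity.

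### Previous results

Theorems A and B of Calegari and Freedman [CF] show that rotations of $S^2$ and $S^1$ are distorted in groups of diffeomorphisms. Avila [Av] and Militon [Mi1] extended them to all recurrent elements of $\mathrm{Diff}_0^\infty(M)$.

The general result of [CF], Theorem C, needs no hypothesis on the maps. Given $h_1,h_2,\ldots\in\mathrm{Homeo}(S^n)$ and functions $g_1,g_2,\ldots$, there is one finitely generated subgroup in which each $h_i$ is distorted faster than $g_i$. In the appendix to [CF], Cornulier deduced from its proof that every length function on $\mathrm{Homeo}(S^n)$ is bounded.

The following was known beyond spheres.

- Le Roux and Mann [LM] proved the analogous statements for $\mathbb R^n$.
- Militon [Mi2] gave a sufficient condition for distortion in terms of the fragmentation norm of a fixed finite cover by balls, and estimated that norm on surfaces.
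- Mann and Rosendal [MR] showed that this norm determines the large scale geometry of $\mathrm{Homeo}_0(M)$. It is unbounded if $\dim M\ge2$ and $\pi_1M$ is infinite [CF, MR].
- Böke [Bö] constructed nontrivial homogeneous quasimorphisms on $\mathrm{Homeo}_0(\mathbb{RP}^2)$. So finiteness of $\pi_1$ does not suffice in dimension two.
- Burago, Ivanov and Polterovich [BIP] and Tsuboi [Ts1, Ts2] bounded the *conjugation-invariant* norms on $\mathrm{Diff}_0(M)$ for $\dim M\ne2,4$. These results hold for every fundamental group, and do not bound the norm of a fixed cover.

Le Roux and Mann [LM, §1] list the case of finite fundamental group, other than spheres, as open. In May 2026 Rosendal [Ro, §8] described it as "completely open".

### New results

**Theorem 1.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge4$, and let $G=\mathrm{Homeo}_0(M)$. The following are equivalent.*

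1. *$\pi_1M$ is finite.*
2. *For every finite open cover of $M$ there is $R$ such that every element of $G$ is a product of $R$ homeomorphisms, each supported in a member of the cover.*
3. *There is an integer $c$ such that, for every sequence $f_1,f_2,\ldots$ in $G$, there are $c$ elements of $G$ in which each $f_i$ is a word of length at most $ci$. In particular, $G$ is strongly distorted in the sense of [CF].*
4. *For all $h_1,h_2,\ldots\in G$ and $g_1,g_2,\ldots:\mathbb N\to\mathbb N$, there is a finitely generated subgroup of $G$ in which every $h_i$ is distorted, with distortion growing faster than $g_i$.*
5. *Every element of $G$ is distorted.*
6. *Every length function on $G$ is bounded.*

The theorem applies, for example, to $\mathbb{CP}^k$ for $k\ge2$, to $S^2\times S^2$, to K3 surfaces, and to real projective spaces and lens spaces of dimension at least four.

Property (3), and hence (4)–(6), passes to $\mathrm{Homeo}(M)$ when $G$ has finite index in it: add coset representatives to the generators. For $M=S^n$ with $n\ge4$, this recovers Theorem C of [CF].

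One half of the proof is a statement about all fundamental groups. A *cell* is an open subset of $M$ homeomorphic to $\mathbb R^n$, of any size and shape. A *multicell* is a finite disjoint union of cells.

**Theorem 2.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge3$. There is $N$ such that every element of $\mathrm{Homeo}_0(M)$ is a product of $N$ homeomorphisms, each with compact support in a multicell.*

For $n\neq4$ this is the topological counterpart of the results of Burago–Ivanov–Polterovich and Tsuboi. Their arguments do not cover general 4-manifolds, and to my knowledge that case is new.

The other half, Proposition 4, passes from arbitrary cells to a fixed cover. The radial contraction of any cell splits into $n$ homeomorphisms supported in thin tubes around arcs. When $\pi_1M$ is finite and $n\ge4$, any system of arcs can be shrunk in boundedly many small steps.

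I do not settle Theorem 1 for three-dimensional spherical space forms other than $S^3$, and I do not treat nonsmoothable manifolds.

## 2. Conventions and tools

Throughout, $M$ is a closed connected Riemannian $n$-manifold with $n\ge3$. An *isotopy* is ambient, has compact support, and starts at the identity. For $X\subset M$ open, $G(X)$ is the group of time-one maps of isotopies supported in $X$. Thus $G=G(M)$. By the Alexander trick, a homeomorphism with compact support in a multicell $E$ belongs to $G(E)$.

A homeomorphism is *$\varepsilon$-small* if it moves every point by less than $\varepsilon$. "Near" means "on a neighbourhood of".

Besides smooth general position, we use three classical facts.

**(F1) Fragmentation** ([EK, Theorem 5.1 and the proof of Corollary 1.3]). For an open cover $U_1,\dots,U_r$ of $M$ there is $\varepsilon>0$ such that every $\varepsilon$-small homeomorphism is a product $f_1\cdots f_r$ with $\operatorname{supp}f_i\subset U_i$. For any open cover $\{W_\alpha\}$ of an open set $X$, the groups $G(W_\alpha)$ generate $G(X)$.

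**(F2) Topological transversality** ([KS, Essay III, §1], [Q2], [FQ, §9.5]). Let $\Sigma\subset\mathbb R^k\times\mathbb R^l$ be a locally flat submanifold, closed as a subset, and let $T=\mathbb R^k\times0$. Call $\Sigma$ *vertical* at a point of $T$ if near that point it equals $Y\times\mathbb R^l$, for a locally flat, possibly empty, submanifold $Y$ of $T$.

Suppose $\Sigma$ is vertical along a closed set $D\subset T$, and let $Q\subset T$ be compact. Then an arbitrarily small isotopy, fixed near $D$, makes $\Sigma$ vertical along $D\cup Q$. If $\dim\Sigma<l$, this makes $\Sigma$ disjoint from $D\cup Q$.

**(F3) Smoothing curves** ([Bi] in dimension three, [Gl] in higher dimensions; for the relative form see also the straightening of 0- and 1-handles in [KS] and [FQ, §8.1]). Let $Y$ be a locally flat 1-manifold, possibly with boundary, that is a closed subset of a smooth manifold of dimension at least three. Suppose $Y$ is smooth near a closed set $D$, and let $Q$ be compact. Then an arbitrarily small isotopy, fixed near $D$, makes $Y$ smooth near $D\cup Q$.

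## 3. Shrinking a cell in boundedly many steps

In this section $n\ge4$ and $\pi_1M$ is finite. Fix $\varepsilon>0$. For $f\in G$, let $\|f\|$ be the least number of $\varepsilon$-small elements of $G$ with product $f$. This is a length function.

Fix an open ball $U$ of diameter less than $\varepsilon$, with centre $x_0$. Elements of $G$ supported in $U$ have norm at most one.

**Lemma 3.** *There is $A=A(M,\varepsilon)$ such that, for every finite disjoint union $\Gamma\subset M$ of locally flat compact arcs, some $g\in G$ satisfies $g(\Gamma)\subset U$ and $\|g\|\le A$.*

*Proof.* Choose $\delta>0$ with $10\delta$ smaller than $\varepsilon$, the radius of $U$, and the injectivity radius of $M$.

The universal cover $p:\widetilde M\to M$ is compact. Let $Z$ be the 1-skeleton of a triangulation of $\widetilde M$ of mesh less than $\delta$. The inclusion of this finite graph is null-homotopic. By uniform continuity there are maps $z_0,\dots,z_N:Z\to\widetilde M$ such that $z_0$ is the inclusion, $pz_N\equiv x_0$, and consecutive maps are $\delta$-close. These choices do not involve $\Gamma$.

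By (F3), one $\varepsilon$-small homeomorphism makes $\Gamma$ smooth. Its inclusion lifts to $\widetilde M$. By simplicial approximation, the lift is $\delta$-close to a map $\alpha:\Gamma\to Z$.

Let $\varphi_0:\Gamma\to M$ be the inclusion. For $0\le j\le N$, let $\varphi_{j+1}$ be a smooth embedding that is $\delta$-close to $pz_j\alpha$. Consecutive $\varphi_j$ are $3\delta$-close, and $\varphi_{N+1}(\Gamma)\subset U$.

The geodesic homotopy from $\varphi_j$ to $\varphi_{j+1}$ has speed less than $3\delta$. A generic one-parameter family of maps of a 1-manifold into $M$ has no double points and no singular points, since these loci have dimensions $3-n$ and $2-n$. So a $C^1$-small perturbation, fixed at both ends, makes the homotopy a path of embeddings.

The velocity of this path extends, by a partition of unity, to a time-dependent vector field on $M$ of length less than $4\delta$. Its time-one map is $\varepsilon$-small and takes $\varphi_j(\Gamma)$ to $\varphi_{j+1}(\Gamma)$. Thus $A=N+2$ works. ∎

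**Proposition 4.** *There is $A'=A'(M,\varepsilon)$ such that $\|f\|\le A'$ whenever $f$ has compact support in a multicell.*

*Proof.* Identify the multicell with finitely many copies of $\mathbb R^n$, so that $\operatorname{supp}f$ lies in the unit balls. Use polar coordinates $(u,r)$, where $u$ ranges over a finite disjoint union $\Omega$ of $(n-1)$-spheres.

Apply Lemma 3 to segments through the origins. It gives $g_*$ with $\|g_*\|\le A$ that takes the origins into $U$. Choose $0<\rho<1$ with $g_*\{r\le\rho\}\subset U$. Let $\phi_t$ be a flow on $(0,\infty)$, supported in $I=[\rho/2,2]$, with $\phi_1(1)<\rho$.

Take the barycentric subdivision of a fine triangulation of $\Omega$. Make it so fine that, for every open vertex star $\operatorname{st}(v)$ and every $r\le3$, the set $\operatorname{st}(v)\times\{r\}$ has diameter less than $\varepsilon$ in $M$. This is possible by uniform continuity.

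For $0\le k<n$, let $V_k$ be the set of barycentres of $k$-simplices. The open stars of the points of $V_k$ are pairwise disjoint; call their union $\Omega_k$. Choose a partition of unity $\lambda_0,\dots,\lambda_{n-1}$ on $\Omega$ with $\operatorname{supp}\lambda_k\subset\Omega_k$, and put
$$b_k(u,r)=\bigl(u,\phi_{\lambda_k(u)}(r)\bigr).$$
The product $b_0\cdots b_{n-1}$ is $(u,r)\mapsto(u,\phi_1(r))$. Hence $g=g_*b_0\cdots b_{n-1}$ takes $\operatorname{supp}f$ into $U$, and
$$\|f\|\le2\|g\|+1.$$

It remains to bound $\|b_k\|$. The set $\Gamma_k=V_k\times I$ is a finite disjoint union of locally flat arcs. Choose $g_k$ with $\|g_k\|\le A$ and $g_k(\Gamma_k)\subset U$.

Each open star is an open cone. So there is an isotopy $\psi_t$ of $\Omega$, supported in $\Omega_k$, that takes $\operatorname{supp}\lambda_k$ so close to $V_k$ that
$$\psi_1(\operatorname{supp}\lambda_k)\times I\subset g_k^{-1}(U).$$
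Let $\chi:(0,\infty)\to[0,1]$ be continuous, equal to $1$ on $I$, and supported in $[\rho/4,3]$. Put
$$c_k(u,r)=(\psi_{\chi(r)}(u),r).$$
This homeomorphism moves points only within the sets $\operatorname{st}(v)\times\{r\}$ with $r\le3$, so it is $\varepsilon$-small.

The conjugate of $b_k$ by $g_kc_k$ is supported in $U$. Therefore $\|b_k\|\le2A+3$, and we may take $A'=2\bigl(A+n(2A+3)\bigr)+1$. ∎

## 4. Proof of Theorem 2

Now $n\ge3$ and $\pi_1M$ is arbitrary. Let $\nu(f)$ be the least number of homeomorphisms with compact support in multicells whose product is $f$.

By (F1), $\nu$ is a conjugation-invariant length function on $G$ that is bounded near the identity. Consequently, **if $\nu$ is bounded on a set, it is bounded on the closure of that set.**

Dual skeleta and displacement are used below as in [BIP, Ts1, Ts2]. The idea of doing all finger moves before all Whitney moves comes from four-dimensional topology; see [Q1].

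Fix a smooth triangulation of $M$ and pass to its barycentric subdivision. A vertex has *type* $k$ if it is the barycentre of a $k$-simplex. Let $K_{\le k}$ be the full subcomplex on the vertices of type at most $k$. Define $K_{<k}$, $K_{\ge k}$ and $K_{>k}$ likewise. Then $\dim K_{\le k}=k$ and $\dim K_{\ge k}=n-k$.

The open stars of the vertices of type $k$ are pairwise disjoint. Each is the open cone on a join $S^{k-1}*S^{n-k-1}$. So each can be identified with $\mathbb R^n$ in such a way that $K_{\le k}$ and $K_{\ge k}$ meet it in complementary coordinate subspaces.

### 4.1 Displacement

**Lemma 5.** *The function $\nu$ is bounded on $G(M\setminus K_{>b})$ if $b<n/2$, and on $G(M\setminus K_{<a})$ if $a>n/2$.*

*Proof.* Let $N$ be the open set in question, and let $Z=K_{\le b}$ or $Z=K_{\ge a}$ respectively. By sliding along the join segments between $Z$ and the complementary subcomplex, elements of $G$ compress any compact subset of $N$ into any neighbourhood of $Z$.

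Since $2\dim Z<n$, general position gives $g\in G$ with $g(Z)\subset N\setminus Z$. Choose a compact neighbourhood $P\subset N$ of $Z\cup g(Z)$. Choose a compression $c$ so that $t=gc$ satisfies $t(P)\subset P\setminus Z$. Then $W=\operatorname{int}P\setminus t(P)$ is a neighbourhood of $Z$, and $W,tW,t^2W,\ldots$ are pairwise disjoint.

Every element of $G(N)$ is conjugate to some $f\in G(W)$. By (F1), write $f=f_1\cdots f_m$, with each $f_k$ supported in a cell contained in $W$. Put
$$x^{(k)}=t^kxt^{-k},\qquad \Phi=\prod_{k=0}^{m-1}(f_{k+1}\cdots f_m)^{(k)}.$$
Comparing the two sides on each $t^kW$ gives
$$t\Phi t^{-1}\Phi^{-1}=f^{-1}\prod_{k=1}^m f_k^{(k)}.$$
The product $\prod_k f_k^{(k)}$ is supported in a multicell. Hence $\nu(f)\le2\nu(t)+1$, and $t$ does not depend on $f$. ∎

### 4.2 The inductive step

Put $X_{a,b}=M\setminus(K_{<a}\cup K_{>b})$, so that $X_{0,n}=M$. Lemma 5 bounds $\nu$ on $G(X_{a,b})$ if $b<n/2$ or $a>n/2$. By induction on $b-a$, Theorem 2 follows from the next proposition.

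**Proposition 6.** *Let $0\le a\le n/2\le b\le n$. If $\nu$ is bounded on $G(X_{a+1,b})$ and on $G(X_{a,b-1})$, then it is bounded on $G(X_{a,b})$.*

Fix $a$ and $b$, and write
$$X=X_{a,b},\qquad S=X\cap K_{\le a},\qquad C=X\cap K_{\ge b},\qquad q=n-b.$$
The sets $S$ and $C$ are locally flat submanifolds of dimensions $a$ and $q$, and are closed in $X$. Their complements in $X$ are $X_{a+1,b}$ and $X_{a,b-1}$.

Let $O_S$ and $O_C$ be the unions of the open stars of the vertices of types $a$ and $b$ respectively. These are multicells in $X$ containing $S$ and $C$. We give $O_C$ the smooth structure of the coordinates chosen above. If $a<b$, then $S\cap C=\emptyset$. If $a=b$, then $S$ and $C$ are complementary coordinate subspaces in each component of $O_C$.

The compactly supported homeomorphisms of $O_C$ that preserve $C$ form a group, and this group normalizes $G(X\setminus C)$. Let $H_C\le G(X)$ be the product of these two groups. Define $H_S$ in the same way. By the hypothesis of Proposition 6,
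$$\nu\text{ is bounded on }H_C\text{ and on }H_S.\tag{1}$$

We will use the following observation, and its analogue for $S$.

$(*)$ *Suppose an isotopy preserves $C$ and is supported in an open subset of $X$ with a smooth structure in which both $C$ and the isotopy are smooth. Then its time-one map lies in $H_C$.*

To see this, subdivide time and cut off the generating vector field with a partition of unity. This writes the map as a product of time-one maps of $C$-preserving isotopies, each supported in $O_C$ or in $X\setminus C$.

For $f\in G(X)$, let $[f]$ denote the double coset $H_CfH_S$.

### 4.3 Finger moves

A *finger chart* for $f\in G(X)$ is an open embedding $e:\mathbb R^{n-1}\times\mathbb R\to X$ such that
$$e^{-1}(C)=E_0\times\{0\},\qquad e^{-1}(fS)=E_1\times\{1\},$$
where $E_0$ and $E_1$ are nonzero linear subspaces. Its *axis* is the locally flat arc $e(\{0\}\times[0,1])$.

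If $u$ is any homeomorphism with compact support in the image of $e$, we write $[f]\to[uf]$. We also allow the trivial arrow $[f]\to[f]$.

An arrow can be realized starting from any representative of its source. Indeed, let $h\in H_C$ and $j\in H_S$. Then $he$ is a finger chart for $hfj$, and $(huh^{-1})(hfj)=h(uf)j$.

Call $k$ *neutral* for $f$ if $k\in H_C\cap fH_Sf^{-1}$. For such $k$, the pair $(ke,kuk^{-1})$ realizes the same arrow from $f$ as $(e,u)$ does. By $(*)$, the time-one map of an isotopy that is smooth in the chart $e$ and preserves both $E_i\times\{i\}$ is neutral.

**Lemma 7.** *An arrow realized from $f$ by a chart with axis $\gamma$ can be realized from $f$ by a chart whose image lies in any given neighbourhood of $\gamma$.*

*Proof.* In the chart, $\operatorname{supp}u$ lies in a box $B=\{|y|<R\}\times(-R,R)$ with $R>1$. After reparametrization, $B$ is itself a finger chart with the same axis.

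Consider the vector field $(y,z)\mapsto(-y,w(z))$, where $w$ is smooth, vanishes on $[0,1]$, and points towards $[0,1]$ elsewhere. Cut it off outside a larger box. Its flow is neutral, fixes the axis, and carries $B$ into any given neighbourhood of the axis. ∎

**Lemma 8.** *If two double cosets are joined by a chain of arrows, traversed in either direction, then there are directed chains from both of them to a common double coset.*

*Proof.* Consider two arrows from $[f]$, realized by $(e,u)$ and $(e',u')$, with axes $\gamma$ and $\gamma'$. Each axis meets $fS\cup C$ only at its endpoints. Since $E_0$ and $E_1$ are nonzero, a neutral element moves the endpoints of $\gamma$ off those of $\gamma'$.

Now $\gamma\cap\gamma'$ is a compact subset of the slab $e(\mathbb R^{n-1}\times(0,1))$, which misses $fS\cup C$. Since $n\ge3$, (F2) moves $\gamma'$ off $\gamma$ by an isotopy of the slab. Its time-one map is neutral.

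By Lemma 7, we may therefore assume that the two charts have disjoint images. Then $u$ and $u'$ commute, $e'$ is a finger chart for $uf$, and $e$ is one for $u'f$. So
$$[uf]\to[uu'f]\leftarrow[u'f].$$

Thus, in any chain, a pair $\leftarrow\cdot\to$ can be replaced by a pair $\to\cdot\leftarrow$. (This is immediate if one of the arrows is trivial.) After finitely many replacements, all forward arrows precede all backward arrows. ∎

**Lemma 9.** *There is a constant $N_0$ such that every directed chain starting at $[f]$ ends at $[uf]$ for some $u\in G(X)$ with $\nu(u)\le N_0$.*

*Proof.* Let $V=M\setminus K_{>1}$. By Lemma 5, $\nu$ is bounded on $G(V)$. So it suffices to find $g\in G$ and a suitable $u\in G(X)\cap G(g^{-1}V)$. We use induction on the length of the chain, starting with $u=g=1$.

Suppose the chain has reached $[uf]$, where $u$ is the time-one map of an isotopy supported in a compact set $Z\subset g^{-1}V$. Realize the next arrow from $uf$, and let $\gamma$ be its axis.

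We have $\dim K_{>1}=n-2$. By (F3) and smooth general position, there is $g'\in G$ arbitrarily close to $g$ with $g'(\gamma)\subset V$. Choose it so close that $g'(Z)\subset V$ as well.

By Lemma 7, the arrow is realized by some $u'$ supported in a chart contained in $g'^{-1}V$. Then $u'u\in G(X)\cap G(g'^{-1}V)$. ∎

### 4.4 Finger moves reach a dense set

Call $f\in G(X)$ *good* if, near $C$, the set $fS$ is a smooth submanifold of $O_C$ transverse to $C$. If $a<b$, this means $fS\cap C=\emptyset$. If $a=b$, it implies that $fS\cap C$ is finite, because $f$ has compact support in $X$.

Let $\mathcal G$ be the set of good $f$ for which $[f]$ is joined to $[1]$ by a chain of arrows, traversed in either direction. Then $1\in\mathcal G$.

**Lemma 10.** *The closure of $\mathcal G$ in $G$ contains $G(X)$.*

*Proof.* Write a component of $O_C$ as $O=\mathbb R^q\times\mathbb R\times\mathbb R^{b-1}$, and put
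$$D=C\cap O=\mathbb R^q\times0\times0,\qquad T=\mathbb R^q\times\mathbb R\times0.$$
A *shear* is the time-one map of the flow $s_t$ of a vector field $\phi\,\partial_{q+1}$ in such a component, where $\phi$ is smooth with compact support.

Any compact subset of $O$ can be moved off $C$ by a shear. So, by (F1), the shears and $G(X\setminus C)$ form a symmetric generating set of $G(X)$. Left multiplication by $G(X\setminus C)$ preserves $\mathcal G$. It therefore suffices to show that $s_1f\in\overline{\mathcal G}$ for every $f\in\mathcal G$ and every shear $s_1$.

**Step 1: smoothing near the track of $C$.** Put $\Sigma=fS$ and $Q=T\cap\operatorname{supp}\phi$. Then $s_t^{-1}(D)\subset D\cup Q$ for all $t$. We make $\Sigma$ smooth near $D\cup Q$ by an arbitrarily small element of $H_C$.

Near each of the finitely many points $p\in\Sigma\cap D$, the manifold $\Sigma$ is a smooth graph over $\{p\}\times\mathbb R^b$. A smooth isotopy with small support, fixing $D$, makes it coincide with that plane near $p$. Now $\Sigma$ is vertical along $D$.

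By (F2), a small isotopy fixed near $D$ makes $\Sigma$ vertical along an open neighbourhood $T_0$ of $D\cup Q$ in $T$. The locally flat submanifold $Y=\Sigma\cap T_0$ is empty or has dimension $a-b+1\le1$, and it is smooth near $D$.

If $\dim Y=1$, then $a=b=n/2$, so $\dim T_0=n/2+1\ge3$. In this case (F3) gives a small isotopy $\psi_t$ of $T_0$, fixed near $D$, that smooths $Y$ near $Q$. Extend it to $O=T\times\mathbb R^{b-1}$ by
$$(x,z)\mapsto(\psi_{t\chi(z)}(x),z),$$
where $\chi$ is a cutoff function equal to $1$ near $0$.

In all cases $\Sigma$ is now smooth near $D\cup Q$. The modified $f$ is still good and has the same double coset.

**Step 2: making the isotopy generic.** Put $f_t=s_tf$ and $\Sigma_t=f_tS$. Each $\Sigma_t$ is smooth near $C$. This persists under small perturbations of $s_t$ supported in a fixed compact subset of $O$.

Apply smooth transversality to perturb $s_t$, keeping $s_0=1$. We arrange that the trace of $\Sigma_t$ is transverse to $D\times[0,1]$ in $O\times[0,1]$. The intersection is empty or is a compact manifold of dimension $a-b+1$. When it is a 1-manifold, we also arrange that time is a Morse function on it.

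After this perturbation, we may assume that $f_t$ is good except at finitely many times $t_0\in(0,1)$, each with a single exceptional point. There are no such times if $b-a\ge2$. Otherwise $a,q\ge1$, and each exceptional point has one of two standard forms.

- If $a=b$, a pair of intersection points is born or dies. There are local coordinates $(x,w,y,z)\in\mathbb R\times\mathbb R^{a-1}\times\mathbb R^{q-1}\times\mathbb R$, depending smoothly on $t$, in which
$$C=\{w=0,\ z=0\},\qquad \Sigma_t=\{y=0,\ z=x^2+t_0-t\}.\tag{2}$$
Here time has been reparametrized and possibly reversed.
- If $b=a+1$, then $\Sigma_t$ crosses $C$. The model is (2) with $x$ omitted, $w\in\mathbb R^a$ and $y\in\mathbb R^q$.

To obtain these models, choose coordinates in which $C$ is as stated and $\Sigma_t$ is a graph $y=Y(x,w,t)$, $z=Z(x,w,t)$. Subtract $Y$ from $y$, and subtract $Z(x,w,t)-Z(x,0,t)$ from $z$. If $x$ is present, apply the Morse lemma with a parameter to $Z(x,0,t)$.

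Fix a small $\delta>0$ and let $0<\eta<\delta^2$. In the coordinates at time $t_0-\eta$, the box
$$B=\{|x|,|w|,|y|<\delta,\ |z|<2\delta^2\}$$
is the image of a finger chart for $f_{t_0-\eta}$. Indeed, reparametrize each $z$-interval as $\mathbb R$, continuously in $x$, so that $0\mapsto0$ and $x^2+\eta\mapsto1$. Then expand the other factors radially. For all small $\eta$, this box contains a fixed neighbourhood of the exceptional point.

**Step 3: following the double coset.** Let $\xi_t$ be the vector field generating $s_t$. Consider a time interval $[t_-,t_+]$ that contains at most one exceptional time, in its interior. Using a partition of unity in space and time, write
$$\xi_t=\alpha_t+\beta_t+\zeta_t,$$
with all three fields compactly supported in $O$, so that:

- $\alpha_t$ is tangent to $C$;
- $\beta_t$ is tangent to $\Sigma_t$ and vanishes near its nonsmooth points;
- $\zeta_t$ is supported very close to the exceptional point, and is zero if there is none.

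Such a splitting exists locally. Off $C$ take $\alpha=\xi$, and off $\Sigma_t$ take $\beta=\xi$. Near a transverse intersection point, use coordinates in which both submanifolds are linear. Near the exceptional point take $\zeta=\xi$.

Let $F_t$, $W_t$ and $h_t$ be the flows of $\xi$, $\alpha+\zeta$ and $\alpha$, starting at time $t_-$. Then
$$F_t=h_tu_tk_t,\qquad\text{where } u_t=h_t^{-1}W_t,\quad k_t=W_t^{-1}F_t.$$
We have $h_t\in H_C$. The isotopy $k_t^{-1}$ is generated by $-F_t^*\beta_t$, which is tangent to $\Sigma_{t_-}$ and vanishes near its nonsmooth points. So $f_{t_-}^{-1}k_tf_{t_-}\in H_S$ by $(*)$. Since $f_{t_+}=F_{t_+}f_{t_-}$, we obtain
$$[f_{t_+}]=[u_{t_+}f_{t_-}].$$

The isotopy $u_t$ is generated by $h_t^*\zeta_t$. If the interval has no exceptional time, then $u_t=1$ and the double coset does not change.

Around an exceptional time, fix the splitting first and then restrict to $t_\pm=t_0\pm\eta$. For small $\eta$, the map $u_{t_+}$ has compact support in $B$. Hence $[f_{t_-}]\to[f_{t_+}]$, with time directed as in (2).

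It follows that $f_1\in\mathcal G$. All the perturbations were arbitrarily small, so the original element $s_1f$ lies in $\overline{\mathcal G}$. ∎

*Proof of Proposition 6.* Let $f\in\mathcal G$. By Lemmas 8 and 9, there are $u,u'$ with $\nu(u),\nu(u')\le N_0$ and $[uf]=[u']$. Thus
$$f\in u^{-1}H_C\,u'H_S.$$
By (1), $\nu$ is bounded on $\mathcal G$. It is therefore bounded on $\overline{\mathcal G}$, which contains $G(X)$ by Lemma 10. ∎

This completes the proof of Theorem 2.

## 5. Proof of Theorem 1

**(1) ⇒ (2).** Given a cover with $r$ members, choose $\varepsilon$ as in (F1). By Theorem 2 and Proposition 4, every element of $G$ is a product of at most $NA'$ homeomorphisms that are $\varepsilon$-small. So $R=rNA'$ works.

**(2) ⇒ (3).** This is the infinite product construction of [CF, §6]. Choose balls $D\subset B$ and elements $\tau,\sigma\in G$ with the following properties.

- $\tau$ has compact support in a cell. The sets $\tau^jB$, $j\in\mathbb Z$, are disjoint, and their diameters tend to zero.
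- $\sigma$ is supported in $B$. The sets $\sigma^kD$, $k\ge0$, are disjoint, and their diameters tend to zero.

Both maps can be obtained by radially conjugating a translation of $\mathbb R^n$ into a ball.

Cover $M$ by the interiors $U_1,\dots,U_r$ of smooth closed balls, and choose $z_l\in G$ with $z_l(U_l)\subset D$. By (2), there are homeomorphisms $u_1,u_2,\ldots$ supported in $D$ such that
$$f_i=\prod_{j=R(i-1)+1}^{Ri}z_{l(j)}^{-1}\,u_j\,z_{l(j)}.$$
Put
$$\Phi=\prod_{j\ge1}\prod_{k\ge0}(\tau^j\sigma^k)\,u_j\,(\tau^j\sigma^k)^{-1}.$$
The factors are supported in disjoint balls whose diameters tend to zero, so $\Phi$ is a homeomorphism. It has compact support in a cell, so $\Phi\in G$.

Let $w_j=\tau^{-j}\Phi\tau^j$. The maps $w_j$ and $\sigma w_j\sigma^{-1}$ agree off $D$. On $D$ they equal $u_j$ and the identity respectively. Thus
$$u_j=w_j\sigma w_j^{-1}\sigma^{-1}.$$
Hence $f_i$ has length at most $R(4Ri+6)$ in the $r+3$ elements $\Phi,\tau,\sigma,z_1,\dots,z_r$.

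**(3) ⇒ (4) ⇒ (5).** Let $i(k)$ take every value infinitely often, and choose $N_k>\max\{k^2,g_{i(k)}(2ck)\}$. Apply (3) to the sequence
$$f_{2k-1}=h_k,\qquad f_{2k}=h_{i(k)}^{N_k}.$$
The resulting subgroup contains every $h_i$, and $h_{i(k)}^{N_k}$ has length at most $2ck$ in it. Since $2ck/N_k\to0$, subadditivity shows that every $h_i$ is distorted. Its distortion grows faster than $g_i$ by the choice of $N_k$. This proves (4), and (5) is a special case.

**(3) ⇒ (6).** This is Cornulier's argument. If $L$ is an unbounded length function, choose $f_i$ with $L(f_i)\ge i^2$. Then (3) gives $L(f_i)=O(i)$, a contradiction.

**(5) ⇒ (1) and (6) ⇒ (1).** Suppose $\pi_1M$ is infinite. As in [CF, §6], we measure displacement in the universal cover. For $g\in G$ with lift $\tilde g$, put
$$L(g)=\sup_{x,y\in\widetilde M}\bigl|d(\tilde gx,\tilde gy)-d(x,y)\bigr|.$$
This does not depend on the lift. It is finite, because a lift obtained from an isotopy moves points a bounded distance. It is a length function.

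We construct $f$ for which $L(f^k)$ grows linearly. This contradicts (6). It also contradicts (5), since on any finitely generated subgroup $L$ is at most a constant times word length.

Let $\Pi\le\pi_1M$ be the subgroup of orientation-preserving loops, which has index at most two. Choose a finite symmetric generating set $\mathcal A$ of $\Pi$ and an infinite geodesic word $a_0a_1a_2\cdots$.

Let $\theta$ be a Smale horseshoe with $|\mathcal A|$ branches, supported in a ball $B$. Thus there are disjoint smooth closed balls $B_a\subset B$, for $a\in\mathcal A$, such that every sequence in $\mathcal A$ is the itinerary of some point. Choose $x$ with $\theta^k(x)\in B_{a_k}$ for all $k\ge0$, and choose $y\notin B$.

By isotopy extension and the disc theorem, there is an isotopy that fixes $y$, drags each $B_a$ around the loop $a$, and returns it pointwise to its original position. Let $\kappa$ be its time-one map, and put $f=\theta\kappa$.

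Fix a lift $\widetilde B$ of $B$, and let $\tilde x\in\widetilde B$ lie over $x$. Lift the dragging isotopy and an isotopy to $\theta$ supported in $B$. The resulting lift $\tilde f$ commutes with deck transformations, fixes the lifts of $y$, and satisfies
$$\tilde f^k(\tilde x)\in a_0a_1\cdots a_{k-1}\widetilde B.$$
By the Švarc–Milnor lemma, $L(f^k)\ge c_1k-c_2$ for some $c_1>0$. ∎
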